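\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\def\ex{\mathrm{E}}
\def\pr{\mathrm{P}}
\def\a{\alpha}
\def\la{\lambda}
\def\de{\delta}
\def\eps{\varepsilon}
\def\ph{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\begin{document}

\title[Vanishing Littlewood--Richardson coefficients]{Extremities of random Young diagrams and enumeration of vanishing Littlewood--Richardson coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{integer partition, Young diagram, longest rows, tallest columns, Littlewood--Richardson coefficient, Horn inequalities, threshold, convergence rate}
\subjclass[2020]{05A16, 05A17, 05E10, 15A42, 60C05}

\begin{abstract}
Pittel's answer to a question of Macdonald shows that almost all Kostka numbers are zero. We settle the corresponding problem for the Littlewood--Richardson coefficients, where the answer is the opposite one. Among all triples of partitions with $|\la|=|\mu|+|\nu|=n$, the fraction with $c^{\la}_{\mu\nu}=0$ is asymptotic to $Cn^{-(\sqrt2-1)/2}$, for an explicit $C\approx 6.93$. If $|\nu|=m\le n/2$ is prescribed, the coefficient is positive with probability $(1-n^{-m/(4n)})^2+o(1)$. We show that a typical triple satisfies all of Horn's inequalities once its longest rows and tallest columns pass a simple test. The probability of passing comes from Pittel's joint limit theorem for these rows and columns.
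\end{abstract}
\maketitle

\section{Introduction and main results}
Let $\Omega_n$ be the set of partitions $\la=(\la_1\ge\la_2\ge\cdots)$ of size $|\la|=n$, each padded with zeros, and let $p_n=|\Omega_n|$. We draw the parts as the rows of a Young diagram, so that the conjugate partition $\la'$ lists the column heights. For $|\la|=|\mu|+|\nu|$, the Littlewood--Richardson coefficient $c^{\la}_{\mu\nu}$ is the coefficient of the Schur function $s_\la$ in $s_\mu s_\nu$. It is symmetric in $\mu,\nu$, and it is unchanged when all three partitions are conjugated. If it is positive, then $\la$ contains both $\mu$ and $\nu$, and $\la$ is dominated by $\mu+\nu$; see Macdonald \cite{Mac}.

The condition $c^{\la}_{\mu\nu}>0$ has many guises, surveyed by Fulton \cite{Ful}. It holds iff some abelian $p$-group of type $\la$ has a subgroup of type $\mu$ with quotient of type $\nu$. It also holds iff $\mu,\nu,\la$ are the spectra of Hermitian matrices $A$, $B$, $A+B$. For a set $I=\{I_1<\dots<I_r\}$ of positive integers put $\tau(I)=(I_r-r,\dots,I_1-1)$. Call $(I,J,K)$ a {\it Horn triple\/} if the three sets have the same size and $c^{\tau(K)}_{\tau(I)\tau(J)}>0$. By the theorems of Klyachko \cite{Kly} and of Knutson and Tao \cite{KT}, partitions with $|\la|=|\mu|+|\nu|$ satisfy $c^{\la}_{\mu\nu}>0$ iff
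\begin{equation}\label{Horn}
\sum_{i\in K}\la_i\le\sum_{i\in I}\mu_i+\sum_{i\in J}\nu_i\quad\text{for every Horn triple }(I,J,K).
\end{equation}
How often do all these inequalities hold?

For the Kostka numbers the question goes back to the 1979 edition of \cite{Mac}. Indeed, $K_{\la\mu}>0$ means that $\la$ dominates $\mu$, and Macdonald asked how likely two partitions of $n$ are to be comparable. Pittel \cite{P99} proved that this probability tends to zero, and in \cite{P18} he found the first rate. Melczer, Michelen and Mukherjee \cite{MMM} improved that rate to a power of $n$. Pak and Panova \cite{PP} set Pittel's theorem against the case of the Kronecker coefficients, which they expect to be almost always nonzero.

The Littlewood--Richardson coefficients lie between these two families: they include the Kostka numbers, and they are special Kronecker coefficients. Their asymptotic theory has mostly concerned diagrams weighted by the dimensions of representations. Biane \cite{Bia} found the shape of a typical constituent of an outer product. Pak, Panova and Yeliussizov \cite{PPY} studied the triples with nearly maximal coefficients, and Slonim \cite{Slo} recently constructed vanishing coefficients for which all three dimensions are nearly maximal. We know of no earlier result, or stated conjecture, on whether the fraction of zeros tends to $0$, to $1$, or to neither.

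Our main result is that almost all of these coefficients are positive, and we find the exact rate. Let $Z(n)$ be the fraction of the triples with $|\la|=|\mu|+|\nu|=n$ for which $c^{\la}_{\mu\nu}=0$. Then (Corollary \ref{all})
\begin{equation}\label{main1}
\begin{gathered}
Z(n)\sim C\,n^{-(\sqrt2-1)/2},\\
C=2\Bigl(\frac{\pi}{\sqrt6}\Bigr)^{\sqrt2-1}\Bigl[\sqrt2\,\Gamma\bigl(1+\sqrt2\bigr)+2^{1/\sqrt2}\,\Gamma\bigl(1+1/\sqrt2\bigr)^2\Bigr]\approx 6.93.
\end{gathered}
\end{equation}
The expression in \eqref{main1} stays above $1/2$ until $n$ is about $3\cdot10^5$, so tables for small $n$ are unlikely to suggest the limit.

We also solve the problem with prescribed sizes. From now on $0\le m\le n/2$, and $\la,\mu,\nu$ are independent and uniform on $\Omega_n$, $\Omega_{n-m}$, $\Omega_m$. Uniformly in $m$ (Theorem \ref{window}),
\begin{equation}\label{main2}
\pr\bigl(c^{\la}_{\mu\nu}>0\bigr)=\bigl(1-n^{-m/(4n)}\bigr)^2+o(1).
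\end{equation}
So the coefficients pass from mostly zero to mostly positive when $m$ is of order $n/\log n$. Everywhere above this threshold, Theorem \ref{rate} gives an asymptotic formula for the probability of a zero.

The idea that we borrow is the central one of \cite{P18}: a question about whole diagrams is reduced to their extremities, and the longest rows and the tallest columns are replaced, {\it jointly}, by functions of two independent random walks. We use the following theorem from \cite[Section 2]{P18}, which builds on Erd\H os and Lehner \cite{EL}, Fristedt \cite{Fri}, and Erd\H os and Richmond \cite{ER}. Fix $0<\gamma<1/4$. Let $X$ be uniform on $\Omega_N$, and let $\ell=\sqrt{6N}/\pi$. Let $S_j$, $S_j'$ be the partial sums of two independent sequences of independent exponential variables of mean $1$. Then the total variation distance between the laws of $(X_j,X'_j)_{j\le N^\gamma}$ and
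\begin{equation}\label{Pittel}
\Bigl(\bigl\lceil \ell\log(\ell/S_j)\bigr\rceil,\ \bigl\lceil \ell\log(\ell/S'_j)\bigr\rceil\Bigr)_{j\le N^\gamma}
\end{equation}
is $O(N^{2\gamma-1/2}\log^3N)$. The independence in \eqref{Pittel} produces the square in \eqref{main2}. The explicit error term is what lets us compute a probability as small as \eqref{main1}.

For the upper bounds of \cite{P18} it was enough that the conditions on the extremities be necessary. We need them to be essentially sufficient as well, and most of our work goes into this. In Section 2 we show that three homothetic convex diagrams with matching areas satisfy \eqref{Horn}, and that for the limit shape of random partitions they do so with room to spare. In Section 3 we cut the extremities off the random triple and check that what remains fits into that room. Sections 4 and 5 contain the probability computations.

Throughout,
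\begin{equation}\label{notation}
\de=\frac mn,\quad a=\sqrt{1-\de},\quad b=\sqrt\de,\quad L=\frac{\sqrt{6n}}{\pi},\quad k=\lfloor n^{1/100}\rfloor .
\end{equation}
Thus $a^2+b^2=1$ and $b\le 2^{-1/2}\le a$, and the values of $\ell$ for $\la,\mu,\nu$ are $L,aL,bL$. In Sections 2--4 we assume that $n$ is large and
\begin{equation}\label{range}
(\log n)^{-3/2}\le\de\le 1/2 .
\end{equation}
All estimates there are uniform in this range.

\section{Horn's inequalities for nearly homothetic convex diagrams}
Identify a set $I$ of positive integers with $\bigcup_{i\in I}(i-1,i]$, and a partition $\la$ with the function $\la(t)=\la_{\lceil t\rceil}$, $t>0$. Write $f[E]=\int_Ef$ and $E^c=(0,\infty)\setminus E$. Then \eqref{Horn} reads $\la[K]\le\mu[I]+\nu[J]$, and in this form it makes sense for any three integrable functions.

For $|I|=r$, the function $x_I(s)=I_{\lceil s\rceil}-\lceil s\rceil$ is nonnegative and nondecreasing on $(0,r]$. Given a nonincreasing integrable $f\ge0$ and $u,v>0$, define
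\[
\Phi_I(u,v)=u\int_0^rf\bigl(us+vx_I(s)\bigr)\,ds=\int_0^{ur}f\bigl(s+vx_I(s/u)\bigr)\,ds .
\]
This is $f[E]$ for the set $E$ obtained by stretching the intervals of $I$ by the factor $u$, and the gaps that precede them by the factor $v$. The second expression shows that
\begin{equation}\label{mono}
\Phi_I(u,v)\text{ is nondecreasing in }u\text{ and nonincreasing in }v .
\end{equation}
Also $\Phi_I(u,u)=u\int_If(ut)\,dt$.

\begin{lemma}\label{convex}
Suppose in addition that $f$ is convex. For every Horn triple, $h>0$ and $0<\theta<1$,
\[
\Phi_K(h,h)\le\theta\,\Phi_I\Bigl(h,\frac h\theta\Bigr)+(1-\theta)\,\Phi_J\Bigl(h,\frac h{1-\theta}\Bigr).
\]
\end{lemma}
\begin{proof}
The partition $\tau(I)+\tau(J)$ dominates $\tau(K)$. Hence the increasing sequence $(I_p+J_p-p)_{p\le r}$ majorizes $(K_p)_{p\le r}$. The function $z\mapsto h\int_{z-1}^zf(ht)\,dt$ is convex for $z\ge1$, so Karamata's inequality gives
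\[
\Phi_K(h,h)\le h\int_0^rf\bigl(hs+hx_I(s)+hx_J(s)\bigr)\,ds .
\]
Now write $s+x_I+x_J=\theta(s+x_I/\theta)+(1-\theta)\bigl(s+x_J/(1-\theta)\bigr)$ and use the convexity of $f$.
\end{proof}

\noindent{\bf Note.} The indices $I_p+J_p-p$ are those of the classical inequalities of Thompson and Freede \cite{TF}. The first step of the proof says that, for a convex $\la$, these inequalities imply all the others.\medskip

Taking $h=1$ and using \eqref{mono}, we obtain in particular
\begin{equation}\label{union}
f[K]\le\int_If\Bigl(\frac t\theta\Bigr)dt+\int_Jf\Bigl(\frac t{1-\theta}\Bigr)dt .
\end{equation}

The limit shape of a uniformly random partition (see Vershik \cite{Ver}) is the graph of
\[
\ph(t)=-\log(1-e^{-t})=\sum_{i\ge1}\frac{e^{-it}}i,\qquad\int_0^\infty\ph=\frac{\pi^2}6 .
\]
This function is decreasing and log-convex. It satisfies $\ph(t)\ge\max\{e^{-t},\log(1/t)\}$ and
\begin{equation}\label{phi}
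\ph(t)\le|\ph'(t)|=\frac1{e^t-1}\le\min\Bigl\{\frac1t,\ \Bigl(1+\frac1t\Bigr)\ph(t)\Bigr\}.
\end{equation}
We will work with its convex truncations
\begin{equation}\label{trunc}
f(t)=\bigl(\ph(t+\eps)-\zeta\bigr)_+ ,
\end{equation}
where $\eps,\zeta>0$ are so small that $\|f\|:=\int_0^\infty f\ge3/2$ and $|f'(1)|\ge1/2$. By \eqref{phi}, $f(t)\le|f'(t)|\le1/t$, except at the one point where $f'$ does not exist. For these $f$ the monotonicity \eqref{mono} can be made quantitative.

\begin{lemma}\label{stretch}
There is an absolute constant $\kappa_1>0$ with the following property. If $f$ is as in \eqref{trunc}, $J$ is finite, $u>0$ and $P=\Phi_J(u,u)/\|f\|$, then
\[
\Phi_J\bigl(u/\sqrt2,\ \sqrt2\,u\bigr)/\|f\|\le P-\kappa_1P(1-P).
\]
\end{lemma}
\begin{proof}
Let $|E|_t$ denote the measure of $E\cap(0,t]$, and put
\[
Q(E)=\int_{E^c}|f'(t)|\,|E|_t\,dt+\int_E|f'(t)|\,|E^c|_t\,dt .
\]
We claim that, for an absolute constant $\kappa_0>0$,
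\begin{equation}\label{cut}
Q(E)\ge\kappa_0\min\bigl\{f[E],\,f[E^c]\bigr\}.
\end{equation}
Since $Q(E)=Q(E^c)$, we may assume that $f[E^c]\ge f[E]$. Then $\ph[E^c]\ge3/4$, whereas $\int_1^\infty\ph<1/2$. So $|E^c|_1\ge s_0$ for an absolute $s_0>0$. The integrand of $Q(E)$ is $|f'(t)|$ times the derivative of $|E|_t|E^c|_t$. Keeping only $t\le1$, and then only $t>1$, we get
\[
Q(E)\ge\tfrac12s_0|E|_1,\qquad Q(E)\ge s_0\,f\bigl[E\cap(1,\infty)\bigr].
\]
Next, integration by parts gives
\[
f\bigl[E\cap(0,1]\bigr]=f(1)|E|_1+\int_0^1|f'(t)|\,|E|_t\,dt\le2|E|_1+Q(E).
\]
Here we used $f(1)\le1$, and we bounded the integrand by $t|f'(t)|\le1$ for $t\in E$. These three estimates prove \eqref{cut}.

Now let $Y(w)=\Phi_J(e^wu,e^{-w}u)/\|f\|$, and let $E=E(w)$ be the corresponding stretched set. At its point $t=e^wus+e^{-w}ux_J(s)$, the two summands are $|E|_t$ and $|E^c|_t$. Since $f$ is Lipschitz and piecewise smooth, we may differentiate under the integral:
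\[
\|f\|\,Y'(w)=\int_E\Bigl(f(t)+\bigl(|E|_t-|E^c|_t\bigr)f'(t)\Bigr)dt=Q(E).
\]
The last equality holds because $f[E]=\int_0^\infty|f'(t)|\,|E|_t\,dt$. By \eqref{cut}, $Y'\ge\kappa_0Y(1-Y)$.

If $P=Y(0)=1$, there is nothing to prove. Otherwise $e^{-\kappa_0w}Y/(1-Y)$ is nondecreasing for $w\le0$. With $q=2^{-\kappa_0/2}$ it follows that
\[
Y(-\log\sqrt2)\le\frac{qP}{1-P+qP}\le P-(1-q)P(1-P).\qedhere
\]
\end{proof}

For any function $f$ and $\a>0$, let $f_\a(t)=\a Lf\bigl(t/(\a L)\bigr)$. Its integral is $\a^2L^2\|f\|$, so the areas under $f_a$ and $f_b$ add up to the area under $f_1$.

\begin{corollary}\label{slack}
There is an absolute $\kappa>0$ such that, for $f$ as in \eqref{trunc} and every Horn triple, the following holds with $P_J:=f_b[J]/(b^2L^2\|f\|)$. If $P_J\le2/3$, then
\begin{equation}\label{small}
(1+\kappa\de)f_1[K]\le(1-\kappa\de)f_a[I]+(1-\kappa)f_b[J].
\end{equation}
If $P_J\ge1/3$, then
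\begin{equation}\label{large}
(1-\kappa\de)f_1[K^c]\ge(1+\kappa\de)f_a[I^c]+(1+\kappa)f_b[J^c].
\end{equation}
\end{corollary}
\begin{proof}
Let $h=1/L$, so that $P_J=\Phi_J(h/b,h/b)/\|f\|$. Define likewise $P_I=\Phi_I(h/a,h/a)/\|f\|$ and $P_K=\Phi_K(h,h)/\|f\|$, and put
\[
G=a^2P_I+b^2P_J-P_K=(1-P_K)-a^2(1-P_I)-b^2(1-P_J).
\]
By Lemma \ref{convex} and \eqref{mono}, $P_K\le\theta P_I+(1-\theta)P_J$ whenever $1-b\le\theta\le a$. Both $a-a^2$ and $b-b^2$ are at least $\de/3$. So the two extreme values of $\theta$ give
\[
G\ge\tfrac13\,\de\,|P_I-P_J| .
\]
Now take $\theta=a^2$. As $b\le2^{-1/2}$, we have $\Phi_J(h,h/b^2)\le\Phi_J(u/\sqrt2,\sqrt2\,u)$ for $u=h/b$. Therefore Lemmas \ref{convex} and \ref{stretch} give
\[
G\ge\kappa_1\de\,P_J(1-P_J).
\]
If $P_J\le2/3$, these two bounds show in turn that $P_J$, $P_I$ and $P_K\le\max\{P_I,P_J\}$ are $O(G/\de)$. Hence $G\ge\kappa\de(P_I+P_J+P_K)$ for a suitable $\kappa$, which implies \eqref{small}. If $P_J\ge1/3$, they show that $1-P_J$ and $1-P_I$ are $O(G/\de)$. So is $1-P_K$, by the second formula for $G$, and \eqref{large} follows.
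\end{proof}

It remains to convert this slack into a tolerance for errors. Set
\[
\eps=\frac kL,\qquad\psi_\a(t)=\a L\,\ph\Bigl(\frac t{\a L}+\eps\Bigr),\qquad\eta=\frac{\de}{\sqrt{\log n}},\qquad\eta'=\frac1{\sqrt{\log n}} .
\]
Call a measurable function $g$, not necessarily monotone, {\it $(\a,\xi)$-close\/} if
\[
\bigl((1-\xi)\psi_\a-k\bigr)_+\le g\le\bigl((1+\xi)\psi_\a-k\bigr)_+\quad\text{on }(0,\infty).
\]

\begin{theorem}\label{core}
Let $\la^\circ$, $\mu^\circ$, $\nu^\circ$ be $(1,\eta)$-close, $(a,\eta)$-close and $(b,\eta')$-close respectively, with $\int\la^\circ=\int\mu^\circ+\int\nu^\circ$. If $n$ is large, then $\la^\circ[K]\le\mu^\circ[I]+\nu^\circ[J]$ for every Horn triple.
\end{theorem}
\begin{proof}
We use two truncations \eqref{trunc}, both with $\eps=k/L$. Let $f$ have $\zeta=L^{-1/2}$, and let $\tilde f$ have $\zeta=k/((1-\eta)L)$. Both converge to $\ph$ in the integral norm. So their values of $P_J$ differ by $o(1)$, uniformly in $J$. Consequently each Horn triple satisfies \eqref{large} for $\tilde f$ or \eqref{small} for $f$. We may assume that $2\eta\le\kappa\de$ and $2\eta'\le\kappa$.\smallskip

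{\bf (1)} Suppose that \eqref{large} holds for $\tilde f$. Here $\tilde f_\a=\bigl(\psi_\a-\a k/(1-\eta)\bigr)_+$. Since $1-a\ge\de/2$, both $a(1+\eta)$ and $b(1+\eta')$ are at most $1-\eta$. Closeness therefore gives
\[
\la^\circ\ge(1-\eta)\tilde f_1,\qquad\mu^\circ\le(1+\eta)\tilde f_a,\qquad\nu^\circ\le(1+\eta')\tilde f_b .
\]
So $\la^\circ[K^c]\ge\mu^\circ[I^c]+\nu^\circ[J^c]$. Subtracting this from the identity for the total integrals, we get the claim.\smallskip

{\bf (2)} Suppose that \eqref{small} holds for $f$. Now $f_\a=(\psi_\a-\a\sqrt L)_+$, and we must also account for the part of $\psi_1$ below the level $\sqrt L$. Put $\beta=1-1/(a+b)$. Since $a+b-1\ge b-b^2$, we have $\beta\ge b/5$. As $\ph(t)\le2e^{-t}$ for $t\ge1$,
\[
2\min\{\psi_1(t),\sqrt L\}\le4L\min\{e^{-t/L},L^{-1/2}\}\le Me^{-t/((a+b)L)},
\]
where $M=4L^{1-\beta/2}$. Hence
\[
\la^\circ\le(1+\eta)f_1+F,\qquad F(t):=\bigl(Me^{-t/((a+b)L)}-k\bigr)_+ ,
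\]
and $F$ is convex and nonincreasing. By \eqref{range}, $M/L\le4\exp\bigl(-(\log n)^{1/4}/21\bigr)$, which is smaller than every fixed negative power of $\log n$. Also $\psi_\a(t)\ge\frac12\a Le^{-t/(\a L)}$. So, for $\theta=a/(a+b)$,
\[
F\Bigl(\frac t\theta\Bigr)\le\bigl(\eta\psi_a(t)-k\bigr)_+,\qquad F\Bigl(\frac t{1-\theta}\Bigr)\le\bigl(\eta'\psi_b(t)-k\bigr)_+ .
\]
Furthermore,
\[
(1-2\eta)f_a+(\eta\psi_a-k)_+\le\bigl((1-\eta)\psi_a-k\bigr)_+\le\mu^\circ .
\]
The first inequality is clear where $f_a=0$, and elsewhere it follows from $(1-2\eta)a\sqrt L\ge k$. In the same way $(1-2\eta')f_b+(\eta'\psi_b-k)_+\le\nu^\circ$. Adding \eqref{small} to the inequality \eqref{union} for $F$, we obtain $\la^\circ[K]\le\mu^\circ[I]+\nu^\circ[J]$.
\end{proof}

\section{Deleting the $k$ longest rows and the $k$ tallest columns}
Put $\Delta=\lfloor L^{0.95}\rfloor$ and $D=0.9L\log L$, and note that $k$ is of order $L^{0.02}$. Let $\mathcal A$ be the event that
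\begin{equation}\label{test}
\mu_j\le\la_j,\qquad\nu_j+\Delta\le\la_j,\qquad\la_j\le\mu_j+\nu_j-\Delta\qquad(1\le j\le k),
\end{equation}
and that $\min\{\mu_1,\nu_1\}\le D$. Let $\mathcal A'$ be the same event for $\la',\mu',\nu'$. We want to show that on $\mathcal A\cap\mathcal A'$ the coefficient is almost never zero.

We need two facts about the remaining parts of the diagrams. The first is a concentration estimate of the kind found in \cite{P97}; we include a short proof. Below, $(X,\a)$ stands for any of $(\la,1)$, $(\mu,a)$, $(\nu,b)$. By \eqref{phi},
\begin{equation}\label{logder}
|\ph_\a'(t)|/\ph_\a(t)\le1/(\a L)+1/t .
\end{equation}

\begin{lemma}\label{regular}
With probability $1-O(n^{-1})$ both of the following hold.

{\rm(i)} For each $(X,\a)$ and all $t\ge k$, $\ |X(t)-\ph_\a(t)|\le k^{-1/3}\max\{\ph_\a(t),k\}$.

{\rm(ii)} For each integer $d\in[0,D]$ there are more than $2k$ integers $i\in[k,\Delta]$ such that $i$ is a part of $\mu$ and $d+i$ is a part of $\la$.
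\end{lemma}
\begin{proof}
We use Fristedt's conditioning device \cite{Fri}. Let $\ell=\sqrt{6N}/\pi$, and let $Z_1,Z_2,\dots$ be independent, with $\pr(Z_i\ge s)=e^{-is/\ell}$ for $s=0,1,\dots$. Given $\sum_iiZ_i=N$, the $Z_i$ are the part multiplicities of a uniform partition of $N$. The conditioning event has probability of order $N^{-3/4}$. So it suffices to bound the failure probabilities by $\exp(-n^{c})$, for some $c>0$, in the unconditioned model.

(i) Conjugation preserves the uniform distribution. So we may replace $X_j$ with $Y_j=\sum_{i\ge j}Z_i$, where $\ell=\a L$. Let $z_i=\ex Z_i=1/(e^{i/\ell}-1)$. For $j=\lceil t\rceil\ge k$, both $\ex Y_j$ and $\ph_\a(t)$ lie between $\ph_\a(j)$ and $\ph_\a(j-1)$. By \eqref{logder} their ratio is $1+O(1/k)$. If $|s|(1+z_i)\le1/4$, then
\[
\log\ex e^{s(Z_i-z_i)}=-\log\bigl(1-z_i(e^s-1)\bigr)-sz_i\le2s^2z_i(1+z_i).
\]
Let $M_j=\max\{\ex Y_j,k\}$. Chernoff's bound with $s=\pm k^{-1/3}/(8(1+z_j))$ yields
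\[
\pr\Bigl(|Y_j-\ex Y_j|\ge\tfrac12k^{-1/3}M_j\Bigr)\le2\exp\Bigl(-\frac{k^{-2/3}M_j}{32(1+z_j)}\Bigr).
\]
For $j\ge\ell$ we have $z_j\le1$. For $k\le j\le\ell$ we have $M_j\ge\ell\ph(1)\ge0.4\,\ell$ and $1+z_j\le2\ell/j$. In both cases $M_j/(1+z_j)\ge k/5$. Now sum over $j\le n$; for $t>n$ the claim is trivial.

(ii) Fix $d$. In the unconditioned model the events in question are independent for different $i$. Each has probability $e^{-i/(aL)}e^{-(d+i)/L}\ge\frac12L^{-0.9}$. The expected number that occur is at least $\frac13L^{0.05}$, which is much larger than $k$. Chernoff's bound and a sum over $d$ finish the proof.
\end{proof}

Assume now that (i), (ii), $\mathcal A$ and $\mathcal A'$ all hold. We prove in three steps that $c^{\la}_{\mu\nu}>0$.\medskip

{\bf (1)} {\it The rows.} For $j\le k$ let $d_j=\mu_j+\nu_j-\la_j$. By \eqref{test}, $0\le d_j\le\min\{\mu_j,\nu_j\}\le D$. Using (ii), choose $i_1,\dots,i_k\in[k,\Delta]$ one after another, so that the $i_j$ are distinct parts of $\mu$ and the $d_j+i_j$ are distinct parts of $\la$. This is possible, since fewer than $2k$ values are excluded at each stage. Call these parts {\it auxiliary\/} rows. By (i),
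\begin{equation}\label{low}
\la(t)>D+\Delta,\qquad\mu(t)>\Delta\qquad\text{for }t\le L^{0.09}.
\end{equation}
In particular, no auxiliary row is among the first $k$ rows.

Since $i_j\le\Delta\le\la_j-\nu_j$, we have
\[
\la_j\ge\mu_j\ge d_j+i_j\ge i_j .
\]
Thus $(\la_j,d_j+i_j)/(\mu_j,i_j)$ is a horizontal strip, and its size is $\nu_j$. By Pieri's rule,
\begin{equation}\label{Pieri}
c^{(\la_j,\,d_j+i_j)}_{(\mu_j,\,i_j),\,(\nu_j)}=1 .
\end{equation}
Delete the first $k$ rows of all three diagrams, together with the auxiliary rows. Call the remaining partitions $\la^-,\mu^-,\nu^-$; then $|\la^-|=|\mu^-|+|\nu^-|$. The conditions \eqref{Horn} are linear, so the triples with a positive coefficient are closed under addition. By conjugation they are also closed under taking the union of the rows. In view of \eqref{Pieri}, it suffices to prove \eqref{Horn} for $\la^-,\mu^-,\nu^-$.\medskip

{\bf (2)} {\it The shape of what is left.} We have $X^-(t)=X(t+k+s)$, where $s=s(t)\in[0,k]$ counts the auxiliary rows deleted above the row in question. By \eqref{low}, $s=0$ unless $t+2k\ge L^{0.09}$. So \eqref{logder} gives $\ph_\a(t+k+s)=\bigl(1+O(kL^{-0.09})\bigr)\ph_\a(t+k)$, and (i) implies
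\[
|X^-(t)-\ph_\a(t+k)|\le2k^{-1/3}\max\{\ph_\a(t+k),k\}.
\]
Next, $\psi_\a(t)=\ph_\a(t+\a k)$. Since $\ph$ is log-convex, the ratio $\ph_\a(t+k)/\psi_\a(t)$ is smallest at $t=0$. Using $|\ph'(t)|\le1/t$ and $\ph(\eps)\ge\frac13\log n$, we get
\[
1\ge\frac{\ph_\a(t+k)}{\psi_\a(t)}\ge\frac{\ph(\eps/\a)}{\ph(\eps)}\ge1-\frac{3\log(1/\a)}{\log n}.
\]
Here $\log(1/a)\le\de$ and $\log(1/b)\le\log\log n$. Hence $|X^--\psi_\a|\le\xi\max\{\psi_\a,k\}$, with $\xi=o(\eta)$ for $\la$ and $\mu$, and with $\xi=o(\eta')$ for $\nu$. In particular, $X^-(t)>k$ forces $\psi_\a(t)>k/2$. It follows that $(X^--k)_+$ is $(\a,2\xi)$-close.\medskip

{\bf (3)} {\it The columns.} Every deleted row has length at least $k$. So for $j\le k$ the $j$-th columns of $\la^-,\mu^-,\nu^-$ have heights
\[
A_j=\la'_j-2k,\qquad B_j=\mu'_j-2k,\qquad C_j=\nu'_j-k .
\]
Put $d'_j=B_j+C_j-A_j$. Since $\mathcal A'$ holds and $\Delta\ge k$, we have $0\le d'_j\le\min\{B_j,C_j\}\le D$. By the dual Pieri rule, the diagram with two columns of heights $A_j,d'_j$ occurs in the product of the single columns of heights $B_j$ and $C_j$. Therefore the three functions
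\begin{equation}\label{columns}
\mathbf 1_{(0,A_j]}+\mathbf 1_{(0,d'_j]},\qquad\mathbf 1_{(0,B_j]},\qquad\mathbf 1_{(0,C_j]}
\end{equation}
satisfy every Horn inequality. Subtracting all $k$ triples \eqref{columns} from $\la^-,\mu^-,\nu^-$ leaves
\[
\la^\circ=(\la^--k)_+-\sum_{j\le k}\mathbf 1_{(0,d'_j]},\qquad\mu^\circ=(\mu^--k)_+,\qquad\nu^\circ=(\nu^--k)_+ ,
\]
and still $\int\la^\circ=\int\mu^\circ+\int\nu^\circ$. The sum in $\la^\circ$ is at most $k$, and it vanishes outside $(0,D]$. On that interval $\psi_1\ge\frac12L^{0.1}$, so $k=o(\eta\psi_1)$ there. By step {\bf (2)}, the functions $\la^\circ,\mu^\circ,\nu^\circ$ meet the conditions of Theorem \ref{core}, and so they satisfy every Horn inequality. Adding the triples \eqref{columns} back, we get \eqref{Horn} for $\la^-,\mu^-,\nu^-$.\medskip

Together with Lemma \ref{regular}, the three steps prove

\begin{theorem}\label{reduction}
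Uniformly in the range \eqref{range},
\[
\pr\bigl(\{c^{\la}_{\mu\nu}=0\}\cap\mathcal A\cap\mathcal A'\bigr)=O(n^{-1}).
\]
\end{theorem}

\section{Vanishing coefficients}
The events $\mathcal A$ and $\mathcal A'$ involve only the first $k$ rows and columns of the three diagrams. Apply Pittel's theorem \eqref{Pittel}, with $\gamma=1/50$, to each diagram. At a cost of $O(n^{-0.45})$ in total variation we may take, for $j\le k$,
\begin{equation}\label{model}
\la_j=\Bigl\lceil L\log\frac L{S_j}\Bigr\rceil,\quad\mu_j=\Bigl\lceil aL\log\frac{aL}{T_j}\Bigr\rceil,\quad\nu_j=\Bigl\lceil bL\log\frac{bL}{U_j}\Bigr\rceil ,
\end{equation}
with an independent copy of this array for the columns. Here $(S_j)$, $(T_j)$, $(U_j)$ are independent walks with exponential steps of mean $1$. Introduce
\[
\sigma_1=\frac1a-1,\qquad\sigma_2=\frac1b-1,\qquad\sigma_3=a+b-1 .
\]
From $a^2+b^2=1$ and $b\le a$ we get
\begin{equation}\label{sigmas}
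\de/2\le\sigma_1\le\sqrt2-1,\qquad\sigma_2\ge\sigma_3\ge\max\{\sigma_1,b/4\}.
\end{equation}
Define
\[
V_{1,j}=aL^{-\sigma_1}S_j^{1/a},\quad V_{2,j}=bL^{-\sigma_2}S_j^{1/b},\quad V_{3,j}=a^{-a}b^{-b}L^{-\sigma_3}T_j^aU_j^b .
\]
If we ignore $\Delta$ and the ceilings, the three inequalities in \eqref{test} fail when, respectively,
\begin{equation}\label{fail}
T_j<V_{1,j},\qquad U_j<V_{2,j},\qquad S_j<V_{3,j}.
\end{equation}
More precisely, each failure event, with or without $\Delta$, lies between the two versions of \eqref{fail} in which the right side is multiplied by $\exp(\pm2\Delta/(bL))=1+o(1)$. In each inequality of \eqref{fail} the two sides are independent.\medskip

{\bf (1)} We have $\ex S_j^s=\Gamma(j+s)/\Gamma(j)\le(j+s)^s$ for $s>0$, and $j!\ge(j/e)^j$. Hence, for $(i,\a)=(1,a)$ or $(2,b)$,
\[
\frac{\ex V_{i,j}^j}{j!}\le\Bigl[2e\Bigl(\frac{2j}{\a L}\Bigr)^{\sigma_i}\Bigr]^j,\qquad\text{and}\qquad\frac{\ex V_{3,j}^j}{j!}\le\Bigl[12\Bigl(\frac{2j}L\Bigr)^{\sigma_3}\Bigr]^j .
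\]
Since $2k/(bL)\le L^{-0.9}$, in all three cases
\begin{equation}\label{moments}
\ex V_{i,j}^j/j!\le\bigl(12L^{-0.9\sigma_i}\bigr)^j\qquad(j\le k).
\end{equation}
Also $\pr(S_j<x)\le x^j/j!$. Therefore
\begin{equation}\label{tail}
\pr\bigl(\text{the $i$-th inequality in \eqref{test} fails at }j\bigr)\le\bigl(24L^{-0.9\sigma_i}\bigr)^j .
\end{equation}
For the remaining condition in $\mathcal A$, the inequality $1/a+1/b\ge2\sqrt2$ gives
\begin{equation}\label{both}
\pr\bigl(\min\{\mu_1,\nu_1\}>D\bigr)=O\bigl(L^{1-0.9/a}L^{1-0.9/b}\bigr)=O(L^{-0.54}).
\end{equation}

{\bf (2)} Suppose now that $\de\log n\to\infty$, and let $w=L^{-\sigma_1}$. By \eqref{sigmas}, $w\to0$ and $w\ge L^{1-\sqrt2}$. Thus \eqref{both}, the total variation error and the error in Theorem \ref{reduction} are all $o(w)$. By \eqref{tail}, the failures with $j\ge2$ have total probability $O(w^{1.8})$.

For $j=1$ we use $\pr(S_1<x)=x+O(x^2)$, along with the bound $\ex V_{i,1}^2\le\ex V_{i,2}^2=O(w^{1.8})$ from \eqref{moments}. It follows that the $i$-th inequality fails at $j=1$ with probability
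\begin{equation}\label{first}
(1+o(1))\,\ex V_{i,1}+O(w^{1.8}),
\end{equation}
whether or not $\Delta$ is present. Let $R=\ex(V_{1,1}+V_{2,1}+V_{3,1})$. Then $R\ge w/2$ and $R=O(w^{0.9})$. So Theorem \ref{reduction} yields
\[
\pr(c^{\la}_{\mu\nu}=0)\le\pr(\mathcal A\text{ fails})+\pr(\mathcal A'\text{ fails})+o(w)\le(2+o(1))R .
\]

{\bf (3)} Conversely, the coefficient vanishes on each of the events
\begin{equation}\label{obvious}
\{\mu_1>\la_1\},\qquad\{\nu_1>\la_1\},\qquad\{\la_1>\mu_1+\nu_1\},
\end{equation}
and on each of their three conjugates. By \eqref{first}, the six probabilities add up to $(2+o(1))R$. Let us bound the pairwise intersections. For actual partitions, the third event in \eqref{obvious} is disjoint from the first two. In the model \eqref{model} the first two are independent given $S_1$, so they occur together with probability $O(\ex[V_{1,1}V_{2,1}])=O(w^{1.8})$. A row event and a column event are independent in the model, so they occur together with probability $O(R^2)$. All the intersections therefore have probability $o(R)$, and Bonferroni's inequality gives $\pr(c^{\la}_{\mu\nu}=0)\ge(2-o(1))R$. Evaluating $R$, we arrive at

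\begin{theorem}\label{rate}
Let $m\le n/2$ and $(m\log n)/n\to\infty$. Then, in the notation \eqref{notation},
\begin{multline*}
\pr(c^{\la}_{\mu\nu}=0)\sim2a\,\Gamma\Bigl(1+\frac1a\Bigr)L^{1-1/a}+2b\,\Gamma\Bigl(1+\frac1b\Bigr)L^{1-1/b}\\
+2\,\frac{\Gamma(1+a)\Gamma(1+b)}{a^ab^b}\,L^{1-a-b},
\end{multline*}
and this probability tends to zero. All but a fraction $o(1)$ of the triples with $c^{\la}_{\mu\nu}=0$ violate one of the inequalities
\[
\max\{\mu_1,\nu_1\}\le\la_1\le\mu_1+\nu_1,\qquad\max\{\mu'_1,\nu'_1\}\le\la'_1\le\mu'_1+\nu'_1 .
\]
\end{theorem}

\begin{corollary}\label{all}
The fraction $Z(n)$ satisfies \eqref{main1}.
\end{corollary}
\begin{proof}
In a uniformly random triple, $|\nu|=m$ has probability proportional to $p_mp_{n-m}$, for $0\le m\le n$. Given the sizes, the three partitions are independent and uniform. By the Hardy--Ramanujan formula, $\log p_N=\pi\sqrt{2N/3}+O(\log(N+2))$. Hence the values with $|m-n/2|>n^{0.8}$ have total probability at most $\exp(-cn^{0.1})$, for some $c>0$. For the other values we may assume by symmetry that $m\le n/2$, and then $a,b=2^{-1/2}+O(n^{-0.2})$. Theorem \ref{rate} applies to every sequence of such $m$, hence uniformly. It gives
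\[
Z(n)\sim2\Bigl[\sqrt2\,\Gamma\bigl(1+\sqrt2\bigr)+2^{1/\sqrt2}\,\Gamma\bigl(1+1/\sqrt2\bigr)^2\Bigr]L^{1-\sqrt2}.\qedhere
\]
\end{proof}

\section{The threshold}
When $m$ is of order $n/\log n$, the first row and column no longer decide the matter alone, and the whole walks in \eqref{model} enter. We need the classical ruin formula (cf.\ Feller \cite[Ch.~XII]{Fel})
\begin{equation}\label{ruin}
\pr(\rho T_j>S_j\text{ for all }j\ge1)=1-1/\rho\qquad(\rho>1).
\end{equation}
To see it, let $W_j=\rho T_j-S_j$ and $s=1-1/\rho$, so that $e^{-sW_j}$ is a martingale of mean $1$. Let $N$ be the first $j\ge1$ with $W_j\le0$. Given $N=j$, the variable $-W_j$ is exponential with mean $1$, by lack of memory. Optional stopping gives $1=\rho\,\pr(N\le j)+\ex[e^{-sW_j};N>j]$. The last term tends to $0$, because $W_j\to\infty$ almost surely. This proves \eqref{ruin}.

Passing to subsequences, it suffices to prove \eqref{main2} when $\de\log n\to t\in[0,\infty]$. The case $t=\infty$ is covered by Theorem \ref{rate}. For finite $t$ put $\rho=e^{t/4}$. Then $L^{-\sigma_1}\to1/\rho$, and $V_{1,j}\to S_j/\rho$ for each $j$. So, for every fixed $j_0$,
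\begin{equation}\label{finite}
\pr(\mu_j\le\la_j\text{ for }j\le j_0)\to\pr(\rho T_j>S_j\text{ for }j\le j_0).
\end{equation}
This uses \eqref{Pittel} only for $\la$ and $\mu$, and so it does not require \eqref{range}.

Let $t=0$. As $j_0\to\infty$, the right side of \eqref{finite} tends to $0$, by comparison with \eqref{ruin} for $\rho$ close to $1$. A positive coefficient requires $\mu\subseteq\la$, so $\pr(c^{\la}_{\mu\nu}>0)\to0$.

Let $0<t<\infty$. Then \eqref{range} holds, and $L^{-\sigma_2},L^{-\sigma_3}\to0$ by \eqref{sigmas}. By \eqref{tail} and \eqref{both}, all the conditions in $\mathcal A\cap\mathcal A'$ other than $\mu_j\le\la_j$ and $\mu'_j\le\la'_j$ hold simultaneously with probability $1-o(1)$. The excepted conditions are necessary for positivity. So Theorem \ref{reduction}, and then the independence of the rows and columns in \eqref{model}, give
\begin{align*}
\pr(c^{\la}_{\mu\nu}>0)&=\pr(\mu_j\le\la_j\text{ and }\mu'_j\le\la'_j\text{ for }j\le k)+o(1)\\
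&=\pr(\mu_j\le\la_j\text{ for }j\le k)^2+o(1).
\end{align*}
With probability $1-o(1)$ we have $S_k\le2k$, and then $V_{1,j}\le L^{-0.9\sigma_1}S_j$ for all $j\le k$. In that case, for large $n$, the inequality $\mu_j>\la_j$ implies $T_j<\rho^{-1/2}S_j$. By the strong law of large numbers, the probability that this happens for some $j>j_0$ tends to $0$ as $j_0\to\infty$. Hence \eqref{finite} and \eqref{ruin} show that $\pr(\mu_j\le\la_j\text{ for }j\le k)\to1-e^{-t/4}$. We have proved

\begin{theorem}\label{window}
As $n\to\infty$, uniformly for $0\le m\le n/2$,
\[
\pr\bigl(c^{\la}_{\mu\nu}>0\bigr)=\bigl(1-n^{-m/(4n)}\bigr)^2+o(1).
\]
\end{theorem}

\noindent{\bf Note.} The upper bounds in this section used only the containment $\mu\subseteq\la$. So the same formula holds for $\pr(\mu\subseteq\la)$, and the probability that $\mu\subseteq\la$ while $c^{\la}_{\mu\nu}=0$ tends to zero uniformly in $m\le n/2$.

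\end{document}
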